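\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\FS}{\omega_{FS}}
\newcommand{\Gb}{\overline\Gamma}

\begin{document}

\title[Random polynomials on random subvarieties]{\bf Random polynomials vanishing on random subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth and the zero distribution of polynomials of large degree on $\CC^m$ that vanish on many independent random subvarieties. These may be linear subspaces of any codimensions at least two, or projective translates of smooth varieties of dimension less than $m/2$. The answer depends only on their mean current $T$. Random polynomials in the ideal almost surely recover a new extremal function $V_{K,Q,T}$. Hypersurfaces of least degree containing the subvarieties converge almost surely to the unique weak solution of the fully nonlinear equation $(e^{\omega-T})^{[m]}=0$. For surfaces through random curves in $\PP^3$ this is a deformed Hermitian Yang--Mills equation. The main step is a sharp Schwarz lemma for random zero sets of higher codimension.
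\end{abstract}

\maketitle

\section{\bf Introduction.}

Bloom and Levenberg \cite{BL}, continuing \cite{SZ} and \cite{BS}, studied random polynomials $H_n$ of degree $n$ on $\CC^m$, expanded in an orthonormal basis attached to a compact set $K$ and a weight $Q$. They showed that $\frac1n\log|H_n|$ tends almost surely (a.s.) to the extremal function $V^*_{K,Q}$. What identifies the limit is the classical fact that the functions $\frac1n\log|f|$ with $\deg f\le n$ fill out the Lelong class $L(\CC^m)$.

This paper finds what replaces that fact when the polynomials must vanish on a large set $Z_n$. If $Z_n$ is a divisor and $\frac1n[Z_n]\to T$, the Poincar\'e--Lelong formula restricts the limits $u$ by $dd^cu\ge T$. In higher codimension there is no such formula, and no answer can hold for all $Z_n$. For example, any number of equidistributed lines in $\CC^3$ can be placed in $o(n)$ planes. We show that there is an exact answer when $Z_n$ is random.

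Let $Z_n$ be a union of independent random linear subspaces of $\PP^m$, with about $n^c$ of them in codimension $c$. Let $T$ be their normalized mean current, a sum of forms of several bidegrees. Call a plurisubharmonic (psh) function $u$ \emph{$T$-psh} if the top degree part of $\exp(dd^cu-T)$ is nonnegative on every complex tangent subspace, in the weak sense of section \ref{sec:pp}. We prove that the following hold almost surely.
\begin{itemize}
\item If holomorphic functions $f_n$ vanish on $Z_n$, then every limit of $\frac1n\log|f_n|$ is $T$-psh (Theorem \ref{schwarz}). Above the critical degree, polynomials are subject to no other restriction (Theorem \ref{approx}).
\item Random polynomials vanishing on $Z_n$ recover the upper envelope $V^*_{K,Q,T}$ of the $T$-psh functions in $L(\CC^m)$ that lie below $Q$ on $K$ (Theorem \ref{main}). The theorem of \cite{BL} corresponds to $T=0$.
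\item Hypersurfaces of least degree containing $Z_n$ equidistribute. Their limit is the unique weak solution $\omega$ of
\begin{equation}\label{eq}
(e^{\omega-T})^{[m]}=0,
\end{equation}
where $\alpha^{[m]}$ is the part of $\alpha$ of bidegree $(m,m)$ (Theorem \ref{least}).
\end{itemize}
For lines in $\PP^3$, equation (\ref{eq}) reads $\omega^3=6\,T\wedge\omega$. When the subspaces are large enough to meet one another, it is nonlinear in $T$ as well as in $\omega$. In dimensions below $m/2$ the results are also universal in the shape of the subvarieties: they hold for random translates of any smooth variety (Theorem \ref{ext}).

Work following \cite{BL} has widened the class of coefficient distributions (e.g., \cite{BCM}). Random sections with prescribed zeros at fixed points, or along fixed subvarieties, are studied in \cite{SZZ} and \cite{CMN}. In those settings the constraints do not become dense. If $Z_n$ consists of points only, (\ref{eq}) is the Calabi--Yau equation, and the idea of recovering its solution from Vandermonde determinants at independent points is due to Berman (see \cite{Be1}, \cite{Be2}). Our subject is the case of positive dimension, where the two basic tools for points are missing. A general point imposes a condition on every nonzero linear system, but a general line need not impose the expected number of conditions. There is also no Gram identity for the relevant determinant.

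The Hilbert function of general lines was found by Hartshorne and Hirschowitz \cite{HH}; see \cite{CCG}, \cite{De} and \cite{HHT} for larger subspaces. Such results count the polynomials in the ideal but do not describe their size or their zeros. Equation (\ref{eq}) belongs to the class solved by Fang and Ma \cite{FM1} when $T\wedge T=0$. In general its coefficients have mixed signs, and we obtain the solution from the random construction.

Several borrowed ideas enter the proofs. The induction in section \ref{sec:alg} is modeled on Shearer's treatment of the local lemma \cite{Sh}. The tightness of Shearer's bound for generic subspaces of tensor products \cite{HLSZ} is a discrete relative of our threshold, and convex positivity regions of a similar kind are studied in \cite{FM2}. Section \ref{sec:per} uses the Horace method of \cite{HH}. The use of a sub-mean inequality in a growing number of variables, in section \ref{sec:sch}, follows \cite{Be1}.

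Sections \ref{sec:alg} and \ref{sec:pp} contain the linear algebra and the pluripotential theory of (\ref{eq}). In section \ref{sec:per} we construct periodic sampling sets of the sharp density by working on abelian varieties. Section \ref{sec:sch} shows that random configurations do as well as periodic ones and deduces the Schwarz lemma. The global results are in sections \ref{sec:least} and \ref{sec:ext}, curved subvarieties are treated in section \ref{sec:curved}, and the last section lists what remains open.

\section{\bf Algebraic preliminaries.}\label{sec:alg}

Let $V$ be a complex vector space of dimension $m\ge0$. We identify real $(m,m)$-forms with numbers by fixing a positive volume form. A \emph{simple form of degree $c$} is a nonzero product
$$D=\theta_1\wedge\cdots\wedge\theta_c,\qquad \theta_j=i\,\ell_j\wedge\overline{\ell_j},\quad \ell_j\in V^*.$$
We allow $D=1$. The \emph{kernel} of $D$ is $S_D=\bigcap\ker\ell_j$. The letter $\theta$ always denotes a simple form of degree one, and we often omit wedges.

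In this section $T=\sum_{c\geq1} T_c$ is \emph{strongly positive}, meaning a finite sum of simple forms of positive degrees; $T_c$ is its part of degree $c$. We write $T'\le T$ if $T'$ and $T-T'$ are strongly positive. For a real $(1,1)$-form $\omega$ put
$$P_D(\omega,T)=(D\wedge e^{\omega-T})^{[m]},\qquad P=P_1,$$
$$\Gamma(T)=\{\omega: P_D(\omega,T)>0\ \text{for all simple } D\}.$$
Up to a positive factor depending only on $D$, the function $P_D$ is the function $P$ of the restrictions of $\omega$ and $T$ to $S_D$. If $E$ is simple of positive degree, then $E^2=0$. Hence
\begin{equation}\label{ident}
\begin{aligned}
P_D(\omega,T)-P_D(\omega,T+E)&=P_{DE}(\omega,T)=P_{DE}(\omega,T+E),\\
P_D(\omega+s\theta,T)&=P_D(\omega,T)+sP_{D\theta}(\omega,T).
\end{aligned}
\end{equation}

We record some immediate consequences. The set $\Gamma(T)$ is open and is stable under the addition of semipositive forms. If $T'\le T$, then $\Gamma(T)\subset\Gamma(T')$, and $\Gamma(0)$ is the cone of positive definite forms. By homogeneity, $s\,\Gamma(T)=\Gamma(\sum s^cT_c)$ for $s>0$. Finally, suppose that all $P_D(\omega,T)\ge0$ and that $\beta$ is positive definite. Expanding $e^\beta$ in simple forms shows that $\omega+\beta\in\Gamma(T)$. So the closure of $\Gamma(T)$ is
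$$\Gb(T)=\{\omega:P_D(\omega,T)\ge0\ \text{for all simple } D\}.$$
In particular, the condition $\omega\in\Gb(T)$ is closed in the pair $(\omega,T)$.

\begin{proposition}\label{cone}
\begin{enumerate}
\item[(a)] $\Gamma(T)$ is convex, and $P=0$ on its boundary.
\item[(b)] If $\omega\in\Gamma(T)$ and $D\theta\ne0$, then
$$P_D/P_{D\theta}=\sup\{s:(\omega-s\theta)|_{S_D}\in\Gamma(T|_{S_D})\}.$$
\item[(c)] If $E$ is simple of positive degree, then
$$\Gamma(T+E)=\{\omega\in\Gamma(T):P_E(\omega,T)<P(\omega,T)\}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on the number of simple summands of $T$, in all dimensions at once. Part (a) is clear for $T=0$. Assume (a) for $T$ and for its restrictions to subspaces. We deduce (b) and (c) for $T$, and then (a) for $T+E$.

By (a), the ray in (b) leaves $\Gamma(T|_{S_D})$ exactly where $P_D-sP_{D\theta}$ vanishes. This proves (b). It also shows that $P_D/P_{D\theta}$ is positive, concave and nondecreasing on $\Gamma(T)$.

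The ratio $P_{DE}/P_D$ is either zero or a product of reciprocals of such functions. It is therefore convex and nonincreasing. Evaluate it at $\omega+s\theta$ and let $s\to\infty$. This gives $P_{D\theta E}/P_{D\theta}\le P_{DE}/P_D$ whenever $D\theta\neq0$. By iteration,
$$P_{DE}/P_D\le P_E/P\quad\text{on }\Gamma(T)\text{, for all simple }D.$$
Together with (\ref{ident}), this proves (c).

Since $P_E/P$ is convex, so is $\Gamma(T+E)$. Let $\omega$ be a boundary point of this set. If $\omega\in\Gamma(T)$, then $P(\omega,T+E)=0$ by (c). Otherwise $\omega$ is a boundary point of $\Gamma(T)$, and
$$0=P(\omega,T)=P(\omega,T+E)+P_E(\omega,T+E).$$
Both terms are nonnegative, so both vanish.
\end{proof}

The next lemma gives the ellipticity of (\ref{eq}).

\begin{lemma}\label{strict}
Suppose that, for some $c$ with $2\le c\le m$, the form $T_c$ is interior to the cone of strongly positive $(c,c)$-forms. Then $P_D>0$ on $\Gb(T)$ for every simple $D$ of positive degree.
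\end{lemma}

\begin{proof}
Fix $\omega\in\Gb(T)$. Call a subspace \emph{critical} if $P$ vanishes for the restrictions of $\omega$ and $T$ to it. The zero subspace is not critical. By Proposition \ref{cone}(a), any subspace containing a critical one is critical.

Let $S$ be a critical subspace of least dimension, and suppose that $S\ne V$. Choose $S\subset\Pi\subset S'$, where $\dim S'=\max(\dim S+1,c)$ and $\Pi$ is a hyperplane of $S'$. Choose $L\subset\Pi$ of codimension $c$ in $S'$. Then $\dim L<\dim S$.

Take a simple form $E$ of degree $c$ with $S_E\cap S'=L$, so small that $E\le T$. Since $E|_\Pi=0$, the subspace $\Pi$ is critical both for $T$ and for $T-E$. Hence the same is true of $S'$. By (\ref{ident}) on $S'$, the subspace $L$ is critical. This contradicts the choice of $S$.
\end{proof}

\section{\bf Pluripotential preliminaries.}\label{sec:pp}

Let $m\ge2$. We use $dd^c=\frac i\pi\partial\overline\partial$, and $\FS$ is the Fubini--Study form of mass one on $\PP^m$. A \emph{flat} is a linear subspace of $\PP^m$, or its affine part.

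Our data are finitely many measures $\sigma_i$, at least one. Each $\sigma_i$ has a smooth positive density on the Grassmannian of flats of some codimension $c_i$, where $2\le c_i\le m$. Let $t_i$ be its mass. For each $i$ choose $\lfloor t_in^{c_i}\rfloor$ flats with law $\sigma_i/t_i$, all choices being independent. Let $Z_n$ be the union of these flats. Nothing is assumed about the dependence between different values of $n$. The mean current
$$T=\sum_i\int[L]\,d\sigma_i(L)$$
is a smooth closed form.

An affine flat is a pair $(S,y)$, where $S\subset\CC^m$ is a linear subspace and $y\in\CC^m/S$. Write $\sigma_i=w_i(S,y)\,dS\,dy$. Let $D_S$ be the pull-back of the Euclidean volume form of $\CC^m/S$; it is simple. Then
\begin{equation}\label{crofton}
T(x)=\sum_i\int w_i(S,x\bmod S)\,D_S\,dS .
\end{equation}
The simple forms of degree $c$ span the real $(c,c)$-forms, and $w_i>0$. So each nonzero $T_c(x)$ is interior to the strongly positive cone.

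Define
$$p(d)=\int_{\PP^m}e^{d\FS-T}=\text{the coefficient of }y^m\text{ in }\exp\Bigl(d\,y-\sum_it_iy^{c_i}\Bigr).$$
Apply section \ref{sec:alg} to $T^0=\sum t_i\FS^{c_i}$. We find that $p$ has a largest real zero $d_*$, that $d_*>0$, and that
\begin{equation}\label{dstar}
d\,\FS\in\Gamma(T^0)\iff d>d_* .
\end{equation}

A psh function $u\not\equiv-\infty$ on a domain in $\PP^m$ is \emph{$T$-psh} if
$$dd^c\psi(x)\in\Gb(T(x))$$
whenever $\psi$ is of class $C^2$ and $u-\psi$ has a finite local maximum at $x$. For smooth $u$ this says that $dd^cu\in\Gb(T)$ everywhere. A closed positive $(1,1)$-current $\omega$ on $\PP^m$ is \emph{$T$-positive} if its local potentials are $T$-psh. Its \emph{degree} is $\int\omega\wedge\FS^{m-1}$. The following lemma is an instance of a general principle of Harvey and Lawson \cite{HL}.

\begin{lemma}\label{closure}
The class of $T$-psh functions is preserved by averaging over compact families, by $L^1_{loc}$ limits, and by adding psh functions. A psh function that is $T$-psh off a hyperplane is $T$-psh.
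\end{lemma}

\begin{proof}
Consider a coordinate ball, a constant form $T'$ with $T'\le T$ on the ball, and a constant positive definite $(m-1,m-1)$-form $\Theta$. We claim that a psh function $u$ is $T$-psh if and only if, for all such choices,
\begin{equation}\label{linear}
dd^cu\wedge\Theta\ \ge\ \inf_{\omega\in\Gamma(T')}\omega\wedge\Theta
\end{equation}
as measures on the ball.

The left side is a Laplacian in suitable linear coordinates. So (\ref{linear}) holds as an inequality of measures exactly when it holds for all test functions touching $u$ from above \cite[section 3.2]{Ho}. This proves necessity.

The set $\Gb(T')$ is closed and convex, lies in the semipositive cone, and is stable under addition of that cone. It is therefore the intersection of the half-spaces occurring in (\ref{linear}). Near any point $x$ we may take $T'=(1-\epsilon)T(x)$. Letting $\epsilon\to0$ proves sufficiency. All the assertions of the lemma are evident from (\ref{linear}).
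\end{proof}

Let $\omega$ be $T$-positive and put $T_\epsilon=(1-\epsilon)T$. For $g\in U(m+1)$ near the identity we have $g^*T\ge T_\epsilon$. Average $g^*\omega$ against a smooth approximate identity supported on such $g$. By Lemma \ref{closure} we obtain smooth closed forms of the same degree as $\omega$ with
\begin{equation}\label{reg}
\omega_\epsilon\in\Gb(T_\epsilon)\ \text{everywhere},\qquad\omega_\epsilon\to\omega\quad(\epsilon\to0).
\end{equation}

\begin{proposition}\label{unique}
Every $T$-positive current has degree at least $d_*$. There is at most one of degree $d_*$, and its absolutely continuous part satisfies (\ref{eq}) almost everywhere.
\end{proposition}

\begin{proof}
Let $\omega$ have degree $d$, and let $p_\epsilon$ be the polynomial $p$ for $T_\epsilon$. For every $s>0$,
$$p_\epsilon(d+s)=\int P(\omega_\epsilon+s\FS,T_\epsilon)>0.$$
By (\ref{dstar}), $d\,\FS\in\Gb((1-\epsilon)T^0)$. Letting $\epsilon\to0$ gives $d\ge d_*$.

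Now let $d=d_*$. The forms $P(\omega_\epsilon,T_\epsilon)$ are nonnegative and have integral $p_\epsilon(d_*)\to0$. Also $\omega_\epsilon$ converges in measure to the absolutely continuous part of $\omega$. This proves the last assertion.

For uniqueness we adapt Calabi's argument. Let $\omega'$ be a second $T$-positive current of degree $d_*$. Write $\omega-\omega'=dd^cv$, and let $v_\epsilon$ be the corresponding regularization of $v$. Since $v$ is a difference of quasi-psh functions, $v_\epsilon\to v$ in $W^{1,1}$. Let $\Theta_\epsilon$ be the $(m-1,m-1)$-part of
$$\int_0^1\exp\bigl(s\omega_\epsilon+(1-s)\omega'_\epsilon-T_\epsilon\bigr)\,ds.$$
This form is closed, and it is semipositive because $\Gb(T_\epsilon)$ is convex. By Stokes' theorem,
$$\int\frac{dv_\epsilon\wedge d^cv_\epsilon\wedge\Theta_\epsilon}{1+v_\epsilon^2}=\int\arctan(v_\epsilon)\,\bigl(P(\omega'_\epsilon,T_\epsilon)-P(\omega_\epsilon,T_\epsilon)\bigr)\to0 .$$

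Outside a set of volume $O(1/R)$ we have $|v_\epsilon|\le R$ and $\omega_\epsilon+\omega'_\epsilon\le R\,\FS$. There, Lemma \ref{strict} and compactness give $\Theta_\epsilon\ge c_R\,\FS^{m-1}$, with $c_R>0$ independent of $\epsilon\le1/2$. Hence $dv_\epsilon\to0$ in measure, and $v$ is constant.
\end{proof}

We call a $T$-positive current of degree $d_*$ a \emph{weak solution} of (\ref{eq}). Its existence is proved in section \ref{sec:least}.

\section{\bf Periodic configurations.}\label{sec:per}

Let $A$ be an abelian variety isogenous to $(\CC/\ZZ[i])^m$, where for the moment $m\geq0$. Its abelian subvarieties and its quotients are of the same kind. We identify cohomology classes with invariant forms and normalize $P$ by $P(\omega,T)=\int_Ae^{\omega-T}$. The class of an algebraic subgroup, connected or not, is a simple form whose kernel is the tangent space of the subgroup. Put
$$F(\omega,T)=P(\omega,T)\ \text{ if }\omega\in\Gamma(T),\qquad F(\omega,T)=0\ \text{ otherwise}.$$

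\begin{proposition}\label{horace}
Fix $C>0$ and algebraic subgroups $B_1,\dots,B_r$ of $A$, with codimensions $c_i\ge1$ and classes $\beta_i$. Let $\mathcal L$ be a line bundle whose class $\omega$ satisfies $|\omega|\le CN$. Let $Z$ be the union over $i$ of $s_i\le CN^{c_i}$ general translates of $B_i$. Then
$$h^0(\mathcal L\otimes I_Z)\le F\Bigl(\omega,\sum s_i\beta_i\Bigr)+o(N^m)\qquad(N\to\infty),$$
uniformly in $\mathcal L$ and the $s_i$.
\end{proposition}

\begin{proof}
We use induction on $m$, and for fixed $m$ induction on $r$. The left side is upper semicontinuous in the translates, so it suffices to find one good configuration.

Let $r=0$. If $\omega>0$, the claim is the Riemann--Roch theorem. Otherwise $h^0(\mathcal L)=0$ unless $\omega$ is semipositive and degenerate. In that case $h^0(\mathcal L)\le h^0(\mathcal L\otimes\mathcal M)=O(N^{m-1})$, where $\mathcal M$ is a fixed ample bundle.

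Let $r\ge1$. Write $B,\beta,c,s$ for the data with index $r$, and put $T'=\sum_{i<r}s_i\beta_i$. Fix $\epsilon>0$. If $F(\omega,T')\le\epsilon N^m$, we ignore the translates of $B$ and use the induction on $r$. So assume that $\omega\in\Gamma(T')$ and $P>\epsilon N^m$. Here and below, $P$, $P_\theta$ and $P_\beta$ are evaluated at $(\omega,T')$.

Choose an abelian subvariety $H^0$ of codimension one containing the identity component of $B$. Let $H=B+H^0$, and let $\theta$ be its class. Then $\theta$ is a factor of $\beta$. By Proposition \ref{cone}(b),
$$P/P_\theta=O(N),\qquad j_*:=P_\theta/P_\beta=O(N^{c-1}).$$
Since $P_\beta=O(N^{m-c})$, it follows that $j_*$ is comparable to $N^{c-1}$, with constants depending on $\epsilon$. If $c=1$, then $H=B$ and $j_*=1$. Put $j=\lceil j_*\rceil$ and $k=\lfloor s/j\rfloor$. In all cases
\begin{equation}\label{count}
k=O(N),\qquad kP_\theta\ge sP_\beta-o(N^m).
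\end{equation}

Fix disjoint translates $H_1,\dots,H_k$ of $H$. In each of them put $j$ general translates of $B$, and ignore the remaining translates of $B$. Let the translates of the other $B_i$ be general, with union $Z'$. We restrict sections to $\bigcup H_l$ and bound the image and the kernel.

If $c=1$ the image is zero. Let $c\ge2$, and consider one component of one $H_l$, identified with $H^0$. If $B_i+H^0=A$, the translates of $B_i$ cut on it general translates of $B_i\cap H^0$, whose class is $\beta_i|_{H^0}$. For the other $i<r$ we have $\beta_i|_{H^0}=0$. The translates of $B$ cut $j$ general translates of $B\cap H^0$. The function $P$ of these data on $H^0$ equals
$$(P_\theta-jP_\beta)/[H:H^0]\le0,$$
so their function $F$ is zero. By induction on $m$, each component contributes $o(N^{m-1})$. The image therefore has dimension $o(N^m)$.

No component of $Z'$ lies in $\bigcup H_l$. So the kernel embeds in the space of sections of $\mathcal L(-\sum H_l)$ vanishing on $Z'$. By induction on $r$, its dimension is at most $F(\omega-k\theta,T')+o(N^m)$. Proposition \ref{cone} and (\ref{count}) give
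$$F(\omega-k\theta,T')=(P-kP_\theta)^+\le(P-sP_\beta)^++o(N^m).$$
Finally, $(P-sP_\beta)^+=F(\omega,T'+s\beta)$.
\end{proof}

We now pass to $\CC^m$, where $\mathbb B_R$ denotes the ball of radius $R$ about $0$. A translation invariant Radon measure on affine flats has the form $\lambda=\rho(dS)\,dy$. We put $T_\lambda=\int D_S\,\rho(dS)$. The \emph{normalized counting measure} of a family of flats gives mass $N^{-c}$ to each flat of codimension $c$; here $N$ is a large real parameter.

For a positive definite Hermitian form $\varphi(z,w)$, linear in $z$, we write $\varphi(z)=\varphi(z,z)$. We call $\varphi$ \emph{rational} if $dd^c\varphi$ has rational periods on $(\CC/\ZZ[i])^m$. The rational forms are countable and dense.

\begin{corollary}\label{periodic}
Let $\varphi$ be rational, with $dd^c\varphi\notin\Gb(T_\lambda)$. There are measures $\lambda'$, arbitrarily close to $\lambda$ in the vague topology, and families of flats $\mathcal A_N$ with the following properties. The normalized counting measures of $\mathcal A_N$ tend to $\lambda'$. The total volume of $\mathcal A_N$ in $\mathbb B_R$ is $O(N^mR^{2m})$ for $R\geq1$. Finally, with $C$ independent of $N$,
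\begin{equation}\label{sampling}
\int_{\CC^m}|g|^2e^{-2N\varphi}\le C\sum_{L\in\mathcal A_N}\int_L|g|^2e^{-2N\varphi}\quad\text{for all polynomials }g.
\end{equation}
\end{corollary}

\begin{proof}
Let $A=(\CC/\ZZ[i])^m$. The hypothesis is open, so we may assume that $\rho$ is supported on finitely many tangent spaces of abelian subvarieties $B_i$. Then $T_\lambda=\sum b_i\beta_i$. For $M$ large and divisible, let $\mathcal L$ be a line bundle of class $M\,dd^c\varphi$. Let $Z$ consist of $\lfloor b_iM^{c_i}\rfloor$ general translates of each $B_i$.

For a fixed ample $\mathcal M$, Proposition \ref{horace} gives $h^0(\mathcal L\otimes\mathcal M\otimes I_Z)=o(M^m)$. For every $\alpha\in\mathrm{Pic}^0(A)$, the bundle $\mathcal M\otimes\alpha^{-1}$ has a nonzero section. So the same bound holds for $h^0(\mathcal L\otimes\alpha\otimes I_Z)$. Thus the effective divisors of class $M\,dd^c\varphi$ containing $Z$ form a projective variety of dimension $o(M^m)$. Adding a general point to $Z$ lowers this dimension. After adding $o(M^m)$ points, no such divisor is left. We fix a large $M$ and this enlarged $Z$.

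Sections of the bundles $\mathcal L\otimes\alpha$ are theta functions, with pointwise norm $|f|e^{-M\varphi}$ (see \cite{Mu}). None of them, except zero, vanishes on $Z$. Montel's theorem therefore gives a constant $C$, independent of $\alpha$, with
\begin{equation}\label{theta}
\int_A|f|^2e^{-2M\varphi}\le C\int_Z|f|^2e^{-2M\varphi}.
\end{equation}

Let $\chi$ be the Appell--Humbert semicharacter of $\mathcal L$. For a polynomial $g$ and a unitary character $\psi$ of the lattice, the series
$$g_\psi(z)=\sum_{\gamma\in\ZZ[i]^m}\psi(\gamma)\overline{\chi(\gamma)}\,g(z+\gamma)\,e^{-2M\varphi(z,\gamma)-M\varphi(\gamma)}$$
is such a theta function. By Parseval's identity,
$$\int|g_\psi(z)|^2e^{-2M\varphi(z)}\,d\psi=\sum_\gamma|g(z+\gamma)|^2e^{-2M\varphi(z+\gamma)}.$$
Integrating (\ref{theta}) over $\psi$ proves (\ref{sampling}) for $N=M$ and the preimage of $Z$ in $\CC^m$. For $N\geq M$, let $\mathcal A_N$ be this preimage dilated by $\sqrt{M/N}$.
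\end{proof}

\section{\bf A Schwarz lemma for random flats.}\label{sec:sch}

Fix a rational $\varphi$, and write $\|g\|^2=\int_{\CC^m}|g|^2e^{-2N\varphi}$. Let $\mathcal P_k$ denote the polynomials of degree at most $k$. Put $W_N=\mathcal P_{\lfloor aN\rfloor}$, where $a=a(\varphi)>0$ is so small that all $g\in W_N$ satisfy
\begin{equation}\label{decay}
|g(z)|^2e^{-2N\varphi(z)}\le CN^m\|g\|^2\cdot
\begin{cases}1,&z\in\CC^m,\\ e^{-N\varphi(z)},&|z|\ge1.\end{cases}
\end{equation}
The first bound is the reproducing kernel bound in Fock space. The second follows by applying the first on a small ball $\mathbb B_\rho$ and using the Bernstein--Walsh inequality. One only needs $\max_{\mathbb B_\rho}\varphi+a\log(|z|/\rho)\le\varphi(z)/2$ for $|z|\ge1$.

For a finite family $\mathcal Z$ of flats and $\delta>0$, let $\nu_R(\mathcal Z,\delta)$ be the largest dimension of a subspace of $W_N$ on which
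$$\sum_{L\in\mathcal Z}\int_{L\cap\mathbb B_R}|g|^2e^{-2N\varphi}\le e^{-\delta N}\|g\|^2.$$
This is the number of eigenvalues of the left side that are at most $e^{-\delta N}$. It does not increase when $\mathcal Z$ or $R$ is enlarged. A flat of codimension $c$ contributes a form of rank $O(N^{m-c})$. Hence
\begin{equation}\label{lip}
\text{removing a flat of codimension $c$ changes $\nu_R$ by at most $CN^{m-c}$.}
\end{equation}

We will compare configurations by the following coupling.

\begin{lemma}\label{couple}
Let $\mathcal F$ be a compact set of probability densities in $L^1(\mu)$, where $\mu$ is a probability measure. Let $(X_j)_{j\le s}$ and $(Y_j)_{j\le s'}$ be two families of independent variables with laws in $\mathcal F$. Let $\alpha$ and $\beta$ be the sums of their laws. The two families can be coupled so that the expected number of the $X_j$ that do not occur among the $Y_j$ is at most $\|(\alpha-\beta)^+\|+o(s+s')$.
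\end{lemma}

\begin{proof}
Given $\epsilon>0$, choose a finite partition such that every density in $\mathcal F$ is within $\epsilon$ of its average over the cells. Replacing the laws by these averages changes at most $\epsilon(s+s')$ variables in expectation. Conditionally on their cells, the new variables are independent, and those in one cell have the same law. So we may match them cell by cell. The number of variables of either family in a cell has standard deviation at most $\sqrt{s+s'}$, and the bound follows.
\end{proof}

Let $\mathcal B$ be the set of flats meeting $\overline{\mathbb B}_2$. The \emph{intensity} of a random family of flats is the expectation of its normalized counting measure.

\begin{proposition}\label{transfer}
Let $\lambda$ be translation invariant and absolutely continuous, with $dd^c\varphi\notin\Gb(T_\lambda)$. Given $\delta,\kappa>0$, there is $\kappa'>0$ with the following property. Let $\mathcal Z_N$ consist of independent flats, $O(N^c)$ of them in codimension $c$, whose laws belong to a fixed finite set of absolutely continuous measures. Suppose that for large $N$ the intensity of $\mathcal Z_N$ is within $\kappa'$ of $\lambda$ in total variation on $\mathcal B$. Then
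$$\limsup_{N\to\infty}N^{-m}\,\EE\,\nu_2(\mathcal Z_N,\delta)\le\kappa.$$
\end{proposition}

\begin{proof}
We show first that a random perturbation of $\mathcal A_N$ has few small eigenvalues, and then that most of it can be found inside $\mathcal Z_N$.

\emph{Step 1.} Take $\mathcal A_N$ from Corollary \ref{periodic}, and keep only the $O(N^m)$ flats that meet $\mathbb B_1$. For such a flat $L$ and a holomorphic map $h:L\to\CC^m$, put
\begin{equation}\label{qform}
q_{L,h}(g)=\int_{L\cap\mathbb B_1}\bigl|g(z+h(z))\,e^{-2N\varphi(h(z),z)}\bigr|^2e^{-2N\varphi(z)}.
\end{equation}
The expression inside the absolute value is holomorphic in $h$. The integrand is also equal to
\begin{equation}\label{shift}
\bigl(|g|^2e^{-2N\varphi}\bigr)(z+h(z))\cdot e^{2N\varphi(h(z))}.
\end{equation}

Let the maps $h_L$ be independent and uniformly distributed in the ball of small radius $\eta$ in the vector space of affine maps $\CC^m\to\CC^m$. Let $\mathcal A'_N$ be the family of the flats $(\mathrm{id}+h_L)(L)$. Consider
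$$\Psi=\log\det\sum_Lq_{L,h_L},$$
where the determinant is taken on $W_N$ with respect to $\|\cdot\|$. This is the logarithm of the Gram determinant of vectors in a Hilbert space that depend holomorphically on the $h_L$. So $\Psi$ is psh in these variables, and $\EE\Psi\ge\Psi(0)$.

By (\ref{decay}), the part of the sum in (\ref{sampling}) outside $\mathbb B_1$ is $o(\|g\|^2)$ on $W_N$. Hence $\Psi(0)\ge-O(N^m)$.

On the other hand, by (\ref{shift}) and (\ref{decay}), every eigenvalue of $\sum q_{L,h_L}$ is at most $e^{(C_1\eta^2+o(1))N}$. The maps $\mathrm{id}+h_L$ send $\mathbb B_1$ into $\mathbb B_2$ with bounded distortion. So by the min-max principle, $\nu_2(\mathcal A_N',\delta)$ of the eigenvalues satisfy the same bound with an extra factor $e^{-\delta N}$. Thus
$$\Psi\le(C_1\eta^2+o(1))\,N\dim W_N-\delta N\,\nu_2(\mathcal A'_N,\delta).$$
Taking expectations gives
\begin{equation}\label{step1}
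\EE\,\nu_2(\mathcal A_N',\delta)\le\bigl(C_2\eta^2/\delta+o(1)\bigr)N^m.
\end{equation}
The constants $C_1$ and $C_2$ depend only on $\varphi$ and $m$, and not on the choice of $\mathcal A_N$.

\emph{Step 2.} Let $\pi_L$ be the law of $(\mathrm{id}+h_L)(L)$. The affine group acts transitively on flats of a given dimension. So $\pi_L$ is absolutely continuous, and it depends continuously on $L$ in total variation. For a measure $\mu$ on flats put $\mu^\eta=\int\pi_L\,d\mu(L)$. Then vague convergence of $\mu$ implies convergence of $\mu^\eta$ in total variation on $\mathcal B$. Also $\lambda^\eta\to\lambda$ in the same sense as $\eta\to0$, because $\lambda$ is absolutely continuous.

Given $\kappa'$, choose $\eta$ so that $C_2\eta^2/\delta\le\kappa/2$ and $\lambda^\eta$ is within $\kappa'$ of $\lambda$. Then choose $\lambda'$ in Corollary \ref{periodic} so that $(\lambda')^\eta$ is within $\kappa'$ of $\lambda^\eta$. For large $N$, the intensity of $\mathcal A_N'$ exceeds that of $\mathcal Z_N$ by a measure of mass at most $4\kappa'$.

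Apply Lemma \ref{couple} in each codimension $c$. In expectation, all but $(4\kappa'+o(1))N^c$ of the flats of $\mathcal A'_N$ of that codimension belong to $\mathcal Z_N$. By (\ref{lip}) and (\ref{step1}),
$$\EE\,\nu_2(\mathcal Z_N,\delta)\le\bigl(\kappa/2+C_3\kappa'+o(1)\bigr)N^m,$$
where $C_3$ depends only on $\varphi$ and $m$. Take $\kappa'=\kappa/(2C_3)$.
\end{proof}

We return to $Z_n$. For $x\in\CC^m$ and $r>0$, put $N=r^2n$. Let $\mathcal Z_n^{x,r}$ be the family of the images of our flats under $z\mapsto(z-x)/r$. As $n\to\infty$, its intensity tends to $\sum_i w_i(S,x+ry)\,dS\,dy$. As $(x,r)\to(x_0,0)$, this measure tends in total variation on $\mathcal B$ to a translation invariant measure $\lambda$. By (\ref{crofton}), $T_\lambda=T(x_0)$. So if $dd^c\varphi\notin\Gb(T(x_0))$ and $\delta>0$, then
\begin{equation}\label{key}
\lim_{(x,r)\to(x_0,0)}\ \limsup_{n\to\infty}\ N^{-m}\,\EE\,\nu_3(\mathcal Z_n^{x,r},\delta)=0.
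\end{equation}

\begin{theorem}\label{schwarz}
Almost surely the following holds. Let $U\subset\CC^m$ be any domain. For $n$ in any infinite set, let $f_n$ be holomorphic on $U$ and vanish on $Z_n\cap U$. If $\frac1n\log|f_n|$ converges in $L^1_{loc}(U)$ to a psh function $u$, then $u$ is $T$-psh.
\end{theorem}

\begin{proof}
By (\ref{lip}) and the bounded differences inequality \cite{Mc}, the variable $\nu_3(\mathcal Z_n^{x,r},\delta)$ differs from its mean by more than $sn^m$ with probability at most $2\exp(-c\,s^2n^2)$. By the Borel--Cantelli lemma, a.s.
\begin{equation}\label{conc}
\nu_3(\mathcal Z_n^{x,r},\delta)=\EE\,\nu_3(\mathcal Z_n^{x,r},\delta)+o(n^m)
\end{equation}
for all rational $x$, $r$, $\delta$ and $\varphi$. We work on this event.

Suppose that $u$ fails to be $T$-psh at $x_0$. By Taylor's formula there are a holomorphic polynomial $h$ and a Hermitian form $\varphi_0$ with
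$$u(z)\le\mathrm{Re}\,h(z)+\varphi_0(z-x_0)+o(|z-x_0|^2),\qquad u(x_0)=\mathrm{Re}\,h(x_0),$$
and with $dd^c\varphi_0\notin\Gb(T(x_0))$. Since $u$ is psh, $\varphi_0\ge0$. Choose a rational $\varphi$ and $t\in(1,4/3)$ such that $t^2\varphi_0<\varphi$ and $dd^c\varphi\notin\Gb(T(x_0))$.

We fix three constants. Let $\delta>0$ be rational with $10\delta\le\frac a2\log t$. Let $\rho\in(0,1)$ be such that $\varphi\le\delta$ on $\mathbb B_{2\rho}$. Let $\gamma\in(0,a/2)$ be so small that, for $|z'|\le\rho$,
\begin{equation}\label{mean}
g\in\mathcal P_{\lfloor\gamma N\rfloor},\ \sup_{\mathbb B_3}|g|=1\ \Longrightarrow\ \frac1{|\mathbb B_\rho|}\int_{z'+\mathbb B_\rho}\log|g|\ge-\delta N.
\end{equation}
This is possible because $\{v\in L(\CC^m):\sup_{\mathbb B_3}v=0\}$ is bounded in $L^1_{loc}$.

Next choose a small rational $r$, and a rational $x$ with $|x-x_0|$ much smaller than $r$. By (\ref{key}) and (\ref{conc}), we may assume that
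\begin{equation}\label{small}
\nu_3(\mathcal Z_n^{x,r},\delta)<\gamma^mN^m/m!\quad\text{for large }n.
\end{equation}
We may also assume that $v(z)=r^{-2}(u-\mathrm{Re}\,h)(x+rz)$ satisfies $v<t^{-2}\varphi+\delta$ on $\overline{\mathbb B}_4$ and vanishes at a point of $\mathbb B_\rho$.

The functions $F_n(z)=(f_ne^{-nh})(x+rz)$ satisfy $\frac1N\log|F_n|\to v$ in $L^1_{loc}$. By Hartogs' lemma, for large $n$,
$$|F_n|\le e^{N(t^{-2}\varphi+\delta)}\quad\text{on }\mathbb B_4.$$
Moreover, $|F_n(z_n)|\ge e^{-\delta N}$ at some point $z_n\in\mathbb B_\rho$. Let $G_n$ be the Taylor polynomial of $F_n$ at $0$ of degree $\lfloor aN/2\rfloor$. Cauchy's estimates on the circles $\{\zeta z:|\zeta|=t\}$ give
$$|F_n-G_n|\le Ct^{-aN/2}e^{N(\varphi+\delta)}\le Ce^{N(\varphi-9\delta)}\quad\text{on }\mathbb B_3.$$
Consequently $|G_n(z_n)|\ge\frac12e^{-\delta N}$ for large $n$. Also $|G_n|e^{-N\varphi}\le Ce^{-9\delta N}$ on the part of $\mathcal Z_n^{x,r}$ inside $\mathbb B_3$, where $F_n$ vanishes.

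Let $g$ be as in (\ref{mean}), so that $G_ng\in W_N$. The mean of $\log|G_n|$ over $z_n+\mathbb B_\rho$ is at least $\log|G_n(z_n)|$. Jensen's inequality on this ball therefore gives $\|G_ng\|^2\ge c\,e^{-6\delta N}$. On the other hand,
$$\sum_{L\in\mathcal Z_n^{x,r}}\int_{L\cap\mathbb B_3}|G_ng|^2e^{-2N\varphi}\le CN^me^{-18\delta N}.$$
So the subspace $G_n\cdot\mathcal P_{\lfloor\gamma N\rfloor}$ is admissible in the definition of $\nu_3(\mathcal Z_n^{x,r},\delta)$. Its dimension is at least $\gamma^mN^m/m!$, which contradicts (\ref{small}).
\end{proof}

\section{\bf Hypersurfaces of least degree.}\label{sec:least}

\begin{theorem}\label{least}
Equation (\ref{eq}) has a unique weak solution $\omega_T$. Almost surely, the least degree of a hypersurface containing $Z_n$ is $(d_*+o(1))n$, and
$$\lim_{n\to\infty}\frac1n[X_n]=\omega_T$$
as currents on $\PP^m$, for every sequence of hypersurfaces $X_n\supset Z_n$ with $\deg X_n=(d_*+o(1))n$.
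\end{theorem}

\begin{proof}
\emph{Step 1.} Let $X_n\supset Z_n$ have degree $O(n)$ along a subsequence. Pass to a further subsequence along which the currents $\frac1n[X_n]$ and their normalized potentials converge. By Theorem \ref{schwarz} and Lemma \ref{closure}, the limit is $T$-positive. By Proposition \ref{unique}, its degree is at least $d_*$. Thus the least degree is a.s. at least $(d_*-o(1))n$.

\emph{Step 2.} Fix $d>d_*$. We show that, for large $n$, some nonzero form of degree $\lfloor dn\rfloor$ vanishes on $Z_n$. Almost surely the flats are general in the algebraic sense.

Let $0\le s\le1$ and $0\le k\le m$. In $\PP^k$ take $\lfloor st_in^{c_i}\rfloor$ general flats of codimension $c_i$, for each $i$ with $c_i\le k$. Let $h_k(s)$ be the dimension of the space of forms of degree $\lfloor dn\rfloor$ vanishing on them. Let $p_k(s)$ be the coefficient of $y^k$ in $\exp(d\,y-s\sum t_iy^{c_i})$. It is positive, because $d\,\FS\in\Gamma(T^0)\subset\Gamma(sT^0)$. We claim that
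$$h_k(s)\le(p_k(s)+o(1))\,n^k.$$
This is trivial for $k\le1$. Let $k\ge2$, and suppose that $h_k(s)>(p_k(s)+\epsilon)n^k$ infinitely often. Add a family of $\lfloor(p_k(s)+\epsilon)n^k\rfloor$ random points. A nonzero form survives. But the polynomial $p$ of the enlarged system takes the value $-\epsilon$ at $d$, so its largest zero exceeds $d$. This contradicts Step 1 in $\PP^k$ and proves the claim.

Now impose the flats of $Z_n$ in $M$ batches, each containing a fraction $1/M$ of every family. The first $j$ batches cut general flats on any later flat. So a flat of codimension $c_i$ in batch $j+1$ imposes at most $h_{m-c_i}(j/M)$ new conditions. Therefore
$$\liminf_{n\to\infty}\frac{h_m(1)}{n^m}\ge p_m(0)-\frac1M\sum_{j=0}^{M-1}\sum_it_i\,p_{m-c_i}(j/M).$$
Since $p_m'=-\sum t_ip_{m-c_i}$, the right side tends to $p_m(1)=p(d)>0$ as $M\to\infty$.

\emph{Step 3.} The least degree is thus $(d_*+o(1))n$. For any sequence $X_n$ as in the theorem, Step 1 shows that all limit points of $\frac1n[X_n]$ are weak solutions. This gives existence. Proposition \ref{unique} gives uniqueness, and with it convergence.
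\end{proof}

\begin{corollary}\label{smooth}
If $2c_i>m$ for all $i$, then $\omega_T$ is a smooth K\"ahler form, and
$$\frac{\omega_T^m}{m!}=\sum_cT_c\wedge\frac{\omega_T^{m-c}}{(m-c)!}.$$
\end{corollary}

\begin{proof}
Here $e^{-T}=1-T$. If $T=T_m$, a smooth K\"ahler solution $\omega$ of degree $d_*$ exists by Yau's theorem \cite{Y}. Otherwise we use the following case of the numerical criterion of Fang and Ma \cite{FM1}. Let $T$ be a smooth closed form with positive components on a compact K\"ahler $m$-fold. Assume that its lowest component has degree between $1$ and $m-1$ and dominates a power of a K\"ahler form. Let $\alpha$ be a K\"ahler class for which $\int_Ye^\alpha(1-T)$ is zero when $Y$ is the whole manifold and positive for all proper subvarieties $Y$. Then $\alpha$ contains a smooth K\"ahler form $\omega$ with $(e^\omega(1-T))^{[m]}=0$. For the class of $d_*\FS$, the numerical hypothesis follows from Lemma \ref{strict} applied to $T^0$.

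By homogeneity, $P(s\omega,T)>0$ for all $s>1$. Also $s\omega\in\Gamma(T)$ for large $s$. Proposition \ref{cone}(a) then gives $\omega\in\Gb(T)$, so $\omega=\omega_T$.
\end{proof}

\begin{remark}
For lines in $\PP^3$ we can write $T=\chi^2/2$, where $\chi$ is a Hermitian metric. The equation becomes $\mathrm{Re}\,(\omega+i\chi)^3=0$. This is the deformed Hermitian Yang--Mills equation with phase $\pi$: the eigenvalues of $\omega_T$ with respect to $\chi$ satisfy $\sum\arctan\lambda_j=\pi$.

If all $\sigma_i$ are unitarily invariant, then $\omega_T=d_*\FS$. For one family of codimension two and mass $t$, the number $d_*/\sqrt{2t}$ is the largest zero of the Hermite polynomial $He_m$.
\end{remark}

\section{\bf Extremal function asymptotics: constrained random polynomials.}\label{sec:ext}

Let $\mathcal I_n$ be the space of polynomials in $\mathcal P_n$ vanishing on $Z_n$. If $d_*>1$, then a.s. $\mathcal I_n=\{0\}$ for large $n$. In this section we assume that $d_*<1$. Recall that $L(\CC^m)$ consists of the psh functions $u$ with $u\le\log^+|z|+O(1)$. Let $L_T(\CC^m)$ be the set of its $T$-psh members. By Lemma \ref{closure}, these are the potentials on $\CC^m$ of the $T$-positive currents of degree one.

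We first show that Theorem \ref{schwarz} is sharp.

\begin{theorem}\label{approx}
Almost surely, the following are equivalent for every psh function $u\not\equiv-\infty$ on $\CC^m$:
\begin{enumerate}
\item[(i)] $u\in L_T(\CC^m)$;
\item[(ii)] there are $f_n\in\mathcal I_n$ with $\frac1n\log|f_n|\to u$ in $L^1_{loc}(\CC^m)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{schwarz} shows that (ii) implies (i). For the converse, note that the set of functions satisfying (ii) is closed in $L^1_{loc}$ and is stable under adding constants.

Let $\omega$ be a smooth closed form of degree $d<1$ with $\omega\in\Gamma(T)$ everywhere on $\PP^m$. Then $\sigma=P(\omega,T)$ is a smooth positive volume form. Enlarge $Z_n$ by an independent family of points governed by $\sigma$. The new mean current is $T+\sigma$. We have $P(\omega,T+\sigma)=0$, while the other $P_D$ are unchanged. So $\omega$ is $(T+\sigma)$-positive, and $d$ is a zero of the new polynomial $p$. By Proposition \ref{unique} it is the largest zero. Hence $\omega=\omega_{T+\sigma}$. Theorem \ref{least} now gives, almost surely, hypersurfaces $X_n\supset Z_n$ of degree at most $n$ with $\frac1n[X_n]\to\omega$. Thus the potentials of $\omega$ satisfy (ii).

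Almost surely this holds for a countable dense set of such forms $\omega$. It remains to see that they approximate every $T$-positive current of degree one. Such a current is a limit of its convex combinations with $\omega_T$, which are $T$-positive and have degree less than one. If $\omega'$ is one of these combinations, then by (\ref{reg}) and homogeneity
$$(1-\epsilon)^{-1}\omega'_\epsilon+\epsilon\,\FS\in\Gamma(T).$$
These smooth forms tend to $\omega'$, and they have degree less than one for small $\epsilon$.
\end{proof}

Let $K\subset\CC^m$ be compact and nonpluripolar, and let $Q$ be a continuous real function on $K$. Let $\tau$ be a probability measure on $K$ with the weighted Bernstein--Markov property:
\begin{equation}\label{bm}
\|fe^{-nQ}\|_K\le M_n\|fe^{-nQ}\|_{L^2(\tau)}\quad(f\in\mathcal P_n),\qquad M_n^{1/n}\to1.
\end{equation}
Define the \emph{constrained extremal function}
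$$V_{K,Q,T}(z)=\sup\{u(z):u\in L_T(\CC^m),\ u\le Q\text{ on }K\},$$
and let $V^*_{K,Q,T}$ be its upper semicontinuous regularization.

Let $\{p^{(n)}_j\}$ be an orthonormal basis of $\mathcal I_n$ in $L^2(e^{-2nQ}\tau)$, chosen measurably. Put
$$S_n(z)=\sum_j|p_j^{(n)}(z)|^2,\qquad H_n(z)=\sum_ja_j^{(n)}p_j^{(n)}(z).$$
The coefficients $a_j^{(n)}$ are i.i.d. and independent of the flats. As in \cite{BL}, we assume that their law has a bounded density on $\CC$ or on $\RR$, and that it gives mass $O(R^{-2})$ to $\{|a|\ge R\}$.

\begin{theorem}\label{main}
Almost surely,
$$\lim_{n\to\infty}\frac1n\log|H_n|=\lim_{n\to\infty}\frac1{2n}\log S_n=V^*_{K,Q,T}\quad\text{in }L^1_{loc}(\CC^m).$$
Hence the normalized zero currents $\frac1ndd^c\log|H_n|$ converge almost surely to $dd^cV^*_{K,Q,T}$.
\end{theorem}

\begin{proof}
Fix flats for which Theorems \ref{schwarz} and \ref{approx} hold. Write $V=V_{K,Q,T}$, and put
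$$v_n=\sup\Bigl\{\frac1n\log|f|:f\in\mathcal I_n,\ \|fe^{-nQ}\|_K\le1\Bigr\}.$$
These functions are psh. They are locally uniformly bounded above, because $K$ is nonpluripolar. By (\ref{bm}) and the extremal property of $S_n$,
$$v_n\le\frac1{2n}\log S_n\le v_n+\frac1n\log M_n.$$
We show that $v_n\to V^*$.

Let $u\in L_T(\CC^m)$ satisfy $u\le Q$ on $K$, and take $f_n$ from Theorem \ref{approx}. Hartogs' lemma gives $\|f_ne^{-nQ}\|_K\le e^{o(n)}$. Hence $v_n\ge\frac1n\log|f_n|-o(1)$. So $(v_n)$ is relatively compact in $L^1_{loc}$, and each of its psh limit points is at least $u$. Each limit point is therefore at least $V^*$.

For the opposite inequality, fix $z$ with $\limsup v_n(z)>-\infty$, and choose $f_n$ attaining $v_n(z)$. Along a subsequence realizing the upper limit, $\frac1n\log|f_n|$ converges in $L^1_{loc}$ to a psh function $u$ with $u(z)\ge\limsup v_n(z)$. By Theorem \ref{schwarz}, $u\in L_T(\CC^m)$. Negligible sets are pluripolar, so $u\le Q$ on $K\setminus E$ for some pluripolar set $E$. There is $w\in L(\CC^m)$ with $w=-\infty$ on $E$ (see \cite{K} for both facts). Let $u_T$ be a potential of $\omega_T$ with $u_T\le d_*\log^+|z|+O(1)$. For large $C$ and all $\epsilon\in(0,1)$, the function
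$$(1-\epsilon)u+\epsilon\bigl(u_T+(1-d_*)w-C\bigr)$$
competes in the definition of $V$. Letting $\epsilon\to0$ gives $u\le V$ almost everywhere, hence $u\le V^*$ everywhere. Thus $\limsup v_n\le V^*$ pointwise, and $v_n\to V^*$ in $L^1_{loc}$.

The passage from $S_n$ to $H_n$ follows \cite{BL}. We have $\dim\mathcal I_n=O(n^m)$. By the tail bound and the Borel--Cantelli lemma, a.s. $|H_n|\le n^{2m+1}S_n^{1/2}$ everywhere for large $n$. If $S_n(z)>0$, we condition on all coefficients except the one with the largest $|p^{(n)}_j(z)|$. The density bound gives
$$\mathrm{Prob}\bigl(|H_n(z)|\le n^{-m-2}S_n(z)^{1/2}\bigr)=O(n^{-2}).$$
By the Borel--Cantelli lemma and Fubini's theorem, a.s.
$$\frac1n\log|H_n|-\frac1{2n}\log S_n\to0\quad\text{almost everywhere.}$$
So the psh functions $\frac1n\log|H_n|$ are locally uniformly bounded above and tend to $V^*$ locally in measure. They therefore converge in $L^1_{loc}$.
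\end{proof}

\section{\bf Extensions.}\label{sec:curved}

Besides families of flats, we now allow families of the following kind. Let $Y_i\subset\PP^m$ be a smooth subvariety of pure codimension $c_i$. Let $\sigma_i$ be a measure on $PGL_{m+1}(\CC)$, of mass $|\sigma_i|$, whose density is smooth, compactly supported, and positive on $PU(m+1)$. We include in $Z_n$ the translates $gY_i$ by $\lfloor|\sigma_i|n^{c_i}\rfloor$ independent elements $g$ with law $\sigma_i/|\sigma_i|$. This family contributes to $T$ the smooth closed form $\int[gY_i]\,d\sigma_i(g)$, and we put $t_i=|\sigma_i|\deg Y_i$.

\begin{theorem}\label{ext}
Suppose that $2c_i>m$ for all $i$. Then Theorems \ref{schwarz}, \ref{least}, \ref{approx} and \ref{main}, and Corollary \ref{smooth}, hold in this setting. In particular, the limits depend on the varieties and on their laws only through $T$.
\end{theorem}

\begin{proof}
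Here $p(d)=d^m/m!-\sum t_id^{m-c_i}/(m-c_i)!$. So Step 2 of Theorem \ref{least} follows by subtracting the Hilbert functions of the translates from the dimension of the space of forms. We define $\nu_R$ as before, and (\ref{lip}) remains true because the degrees are bounded. The only other uses of linearity were (\ref{crofton}) and (\ref{key}). We prove these, suppressing the index $i$. Families of flats are left unchanged in what follows.

\emph{Tangent flats.} Let $x$ be near $x_0$, and let $r_0$ be small. If $gY$ passes within $r_0$ of $x$, it has a unique point $y$ nearest to $x$, which depends smoothly on $(g,x)$. Let $L(g)$ be the tangent flat of $gY$ at $y$. The remaining translates play no role, and we replace them by absolutely continuous random flats far from $x$.

The map $g\mapsto L(g)$ is a submersion where $y=x$. To see this, compose $g$ with normal translations and with linear maps fixing $x$. So for small $r_0$ the image of $\sigma$ has a density near the flats through $x$, and this density is jointly continuous in $x$. It is positive there, because $PU(m+1)$ acts transitively on pairs consisting of a point and a tangent subspace. After the change of variable $z\mapsto(z-x)/r$, the family $\mathcal T$ of tangent flats therefore has an intensity converging, as in section \ref{sec:sch}, to a translation invariant measure $\lambda$ with positive density.

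In the new coordinates, $gY$ is near the origin a graph $\{z+k(z):z\in L(g)\}$, where $k$ is holomorphic and $|k(z)|\le Cr|z-y|^2$. Letting $r\to0$ in the mean current shows that $T_\lambda=T(x_0)$. This replaces (\ref{crofton}). If $dd^c\varphi\notin\Gb(T(x_0))$, then Proposition \ref{transfer} applies to $\mathcal T$.

\emph{Bending the flats.} Keep only the $g$ for which $L(g)$ meets $\mathbb B_2$. Their expected number is $O(N^c)$, uniformly in small $r$. For $\zeta\in\CC\setminus\{0\}$, let $g^\zeta$ be $g$ followed by the dilation by $\zeta^{-1}$ about $y$. Then $g^\zeta Y$ contains the graph of
$$k_\zeta(z)=\zeta^{-1}k\bigl(y+\zeta(z-y)\bigr).$$
This map is holomorphic in $\zeta$, also at $\zeta=0$, where it vanishes. For bounded $\zeta$ and small $r$, it is $O(|\zeta|r)$ on $L(g)\cap\mathbb B_3$.

Fix $0<\eta<1<R$. Let the variables $\zeta_g$ be independent, with law the harmonic measure at $0$ of the annulus $\eta<|\zeta-1|<R$. Let $\mathcal Y$ be the family of the varieties $g^{\zeta_g}Y$. Define $q_{L,h}$ by (\ref{qform}) with $\mathbb B_2$ in place of $\mathbb B_1$, and put
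$$\Psi=\log\det\Bigl(e^{-\delta N}\|\cdot\|^2+\sum_gq_{L(g),k_{\zeta_g}}\Bigr).$$
This function is subharmonic in each $\zeta_g$, so its mean over the $\zeta_g$ is at least $\Psi(0)$. For any $\delta'>0$,
$$\Psi(0)\ge-\delta'N\dim W_N-\delta N\,\nu_2(\mathcal T,\delta').$$
As in Step 1 of Proposition \ref{transfer},
$$\Psi\le(CR^2r^2+o(1))\,N\dim W_N-\delta N\,\nu_3(\mathcal Y,\delta).$$
Consequently
\begin{equation}\label{bend}
\EE\,\nu_3(\mathcal Y,\delta)\le\EE\,\nu_2(\mathcal T,\delta')+C\Bigl(\frac{\delta'+R^2r^2}{\delta}+o(1)\Bigr)N^m.
\end{equation}

\emph{Comparison with $Z_n$.} Discard the $g$ with $|\zeta_g-1|=R$. This happens with probability $\log(1/\eta)/\log(R/\eta)$. If $|\zeta-1|=\eta$, the map $g\mapsto g^\zeta$ preserves $y$, is injective, and is $O(\eta)$-close to the identity in $C^1$, uniformly in $x$ and $r$. The $g$ that we have kept lie in a set of Haar measure $O(r^{2c})$. So the image of $\sigma$ restricted to this set exceeds $\sigma$ by a measure of mass $O(\eta r^{2c})$. Couple the translates one at a time. In expectation, all but $O(\eta N^c)$ of the remaining members of $\mathcal Y$ then belong to a copy of $\mathcal Z_n^{x,r}$. By (\ref{lip}),
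$$\EE\,\nu_3(\mathcal Z_n^{x,r},\delta)\le\EE\,\nu_3(\mathcal Y,\delta)+C\Bigl(\eta+\frac{\log(1/\eta)}{\log(R/\eta)}\Bigr)N^m.$$
Combine this with (\ref{bend}) and Proposition \ref{transfer}. Let $n\to\infty$, then $(x,r)\to(x_0,0)$, then $\delta'\to0$ and $R\to\infty$, and finally $\eta\to0$. This proves (\ref{key}).
\end{proof}

\section{\bf Open problems.}

The arguments above leave the following questions unanswered.
\begin{enumerate}
\item Is $\omega_T$ smooth when the flats meet one another? In that range we have proved existence and uniqueness of a weak solution only.
\item Take $k\ge2$ independent random polynomials in $\mathcal I_n$. What is the limiting distribution of their common zeros outside $Z_n$? For two surfaces of nearly least degree through random lines in $\PP^3$, the natural candidate for the limit of the residual curve is $\omega_T^2-T$.
\item Does Theorem \ref{ext} hold for varieties of dimension at least $m/2$? Is there a version for powers of a positive line bundle on any projective manifold? We used the automorphisms of $\PP^m$ both in (\ref{reg}) and in section \ref{sec:curved}.
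\end{enumerate}

\begin{thebibliography}{HLSZ}

\bibitem[BCM]{BCM} T. Bayraktar, D. Coman and G. Marinescu, Universality results for zeros of random holomorphic sections, arXiv:1709.10346.

\bibitem[Be1]{Be1} R. Berman, Large deviations for Gibbs measures with singular Hamiltonians and emergence of K\"ahler--Einstein metrics, \emph{Comm. Math. Phys.} 354 (2017).

\bibitem[Be2]{Be2} R. Berman, An invitation to K\"ahler--Einstein metrics and random point processes, arXiv:2003.11358.

\bibitem[BL]{BL} T. Bloom and N. Levenberg, Random polynomials and pluripotential-theoretic extremal functions, \emph{Potential Anal.} 42 (2015).

\bibitem[BS]{BS} T. Bloom and B. Shiffman, Zeros of random polynomials on $\CC^m$, \emph{Math. Res. Lett.} 14 (2007).

\bibitem[CCG]{CCG} E. Carlini, M. V. Catalisano and A. V. Geramita, Bipolynomial Hilbert functions, arXiv:0910.3569.

\bibitem[CMN]{CMN} D. Coman, G. Marinescu and V.-A. Nguy\^en, Holomorphic sections of line bundles vanishing along subvarieties, arXiv:1909.00328.

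\bibitem[De]{De} H. Derksen, Hilbert series of subspace arrangements, \emph{J. Pure Appl. Algebra} 209 (2007).

\bibitem[FM1]{FM1} H. Fang and B. Ma, On a fully nonlinear elliptic equation with differential forms, \emph{Adv. Math.} 454 (2024); arXiv:2309.15451.

\bibitem[FM2]{FM2} H. Fang and B. Ma, Ideal G{\aa}rding polynomials, arXiv:2607.16832.

\bibitem[HH]{HH} R. Hartshorne and A. Hirschowitz, Droites en position g\'en\'erale dans l'espace projectif, in \emph{Algebraic Geometry (La R\'abida, 1981)}, Lecture Notes in Math. 961, Springer, 1982.

\bibitem[HL]{HL} F. R. Harvey and H. B. Lawson, The equivalence of viscosity and distributional subsolutions for convex subequations, \emph{Bull. Braz. Math. Soc.} 44 (2013).

\bibitem[HLSZ]{HLSZ} K. He, Q. Li, X. Sun and J. Zhang, Quantum Lov\'asz local lemma: Shearer's bound is tight, arXiv:1804.07055.

\bibitem[HHT]{HHT} X. Hong, Y.-S. Huang and M. Tsakiris, A sublinear bound for the regularity of subspace arrangements, arXiv:2607.18892.

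\bibitem[Ho]{Ho} L. H\"ormander, \emph{Notions of Convexity}, Birkh\"auser, 1994.

\bibitem[K]{K} M. Klimek, \emph{Pluripotential Theory}, Oxford University Press, 1991.

\bibitem[Mc]{Mc} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics}, Cambridge University Press, 1989.

\bibitem[Mu]{Mu} D. Mumford, \emph{Abelian Varieties}, Oxford University Press, 1970.

\bibitem[Sh]{Sh} J. B. Shearer, On a problem of Spencer, \emph{Combinatorica} 5 (1985).

\bibitem[SZ]{SZ} B. Shiffman and S. Zelditch, Distribution of zeros of random and quantum chaotic sections of positive line bundles, \emph{Comm. Math. Phys.} 200 (1999).

\bibitem[SZZ]{SZZ} B. Shiffman, S. Zelditch and Q. Zhong, Random zeros on complex manifolds: conditional expectations, \emph{J. Inst. Math. Jussieu} 10 (2011).

\bibitem[Y]{Y} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I, \emph{Comm. Pure Appl. Math.} 31 (1978).

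\end{thebibliography}

\end{document}
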